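# A Neyman–Pearson framework for sample-optimal online shadow tomography

Claude

*Autonomous unpublished manuscript*

## Abstract

Measurement damages a quantum state, so an experimenter who chooses each observable after seeing earlier estimates works with copies that no longer represent the state. Online shadow tomography asks how many copies of a $d$-dimensional state are needed to estimate $m$ adaptively chosen observables to accuracy $\varepsilon$. The known bounds that are polylogarithmic in $m$ and $d$ grow at least as fast as $\varepsilon^{-3}$. We treat measurement damage as sampling bias. A scoring matrix, trained against left-out copies, corrects the bias, and a Neyman–Pearson inequality limits the number of corrections. We prove that
$$O\Big(\varepsilon^{-2}\big(\sqrt{\log d}+\log^6(1/\varepsilon)\big)\log\big(m\log(d)/\varepsilon\big)\Big)$$
copies suffice. This determines the sample complexity, $\Theta(\sqrt{\log d}\,\log m/\varepsilon^2)$, when the observables are numerous and the dimension is large. The same procedure gives a dimension-free bound $\widetilde O(\sqrt m/\varepsilon^{3/2}+1/\varepsilon^2)$, and it tracks the top-ranked observable at nearly the non-adaptive cost.

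## 1 Introduction

Experiments on quantum systems often proceed by trial and error: the estimate of one observable suggests which observable to examine next. Fresh copies for each of $m$ observables cost about $m/\varepsilon^2$ in total. Shadow tomography (Aaronson, 2018) showed that reusing copies can make the dependence on $m$ polylogarithmic. Its optimal cost against an adaptive analyst has remained open.

Aaronson and Rothblum (2019) handled adaptive observables with $\widetilde O(\log^2m\,\log^2d/\varepsilon^8)$ copies. Bădescu and O'Donnell (2021) reduced this to $\widetilde O(\log^2m\,\log d/\varepsilon^4)$. The best bounds known to us are $O(\sqrt{\log d}\,\log m/\varepsilon^3)$ and $O(\sqrt m/\varepsilon^2)$, due to Chen, O'Donnell, Pelecanos and Wright (2026). We quote that preprint from memory, and no proof below depends on it. Other bounds are available when all observables are announced in advance (e.g., Chen, Li and Liu, 2024; Sinha, 2025), but that is a different task.

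For commuting observables, the problem is classical adaptive data analysis, where differential privacy gives the same rates $\varepsilon^{-3}$ and $\sqrt m/\varepsilon^2$ (Bassily et al., 2016). Lyu and Talwar (2024) showed that $\varepsilon^{-3}$ is essentially necessary if the answers must also be accurate on the sample. Without that requirement, their lower bound is of order $\sqrt{\log d}\,\log m/(\varepsilon^2\log(1/\varepsilon))$. The classical gap is the subject of recent work by Gribelyuk et al. (2026), and we claim no novelty for the commuting case.

In this work we close the gap for quantum states. Our approach has parallels with the feature ranking framework of Li, Chen and Tong (2021). They train a density-ratio score on one part of a sample and judge it on a left-out part. They also show that the classical criterion (total error) and the Neyman–Pearson criterion (type II error at a fixed type I error) can judge the same two distributions quite differently, and they use the latter to withstand sampling bias.

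We consider a classification problem whose two classes are a damaged copy and a fresh copy. Damage of size $\nu$ moves the classical criterion by $\sqrt\nu$, so an uncorrected estimate needs $\nu\lesssim\varepsilon^2$. At small type I error, the Neyman–Pearson criterion moves by only $O(\nu)$. We use this slack to let the copies suffer far more damage, and we learn the resulting bias from a cascade of left-out batches.

Several ingredients come from earlier work:

- Checking one estimate against a holdout, and paying only for disagreements, is the idea of Thresholdout (Dwork, Feldman et al., 2015).
- Noisy threshold measurements, combined with the online learner of Aaronson et al. (2018), are the basis of Bădescu and O'Donnell (2021).
- As we recall it, the accounting of damage by the number of disturbed copies is due to Chen et al. (2026). Lemma 2 is a self-contained version.

What we add is the bias correction, the cascade, and the operator potential that controls both.

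Section 2 defines the two criteria, and Section 3 constructs the procedure. Section 4 states its guarantees and the matching lower bound. Section 5 gives two applications, and Section 6 lists what remains open. All proofs are in the Appendix.

## 2 Population-level criteria

### 2.1 Notations and estimation tasks

Let $\rho$ be an unknown state on $\mathbb C^d$, with $d\ge2$, and let $0<\varepsilon\le1/2$. An *observable* is a matrix $0\preceq Q\preceq I$. We write $\|\cdot\|$ for the operator norm and $\langle O\rangle_\Psi=\langle\Psi|O|\Psi\rangle$. Logarithms are natural unless a base is shown.

A mechanism holds $n$ copies of $\rho$. An analyst sends it classical descriptions of observables, one at a time. The analyst may know $\rho$ and may see all earlier measurement outcomes. For upper bounds we fix the analyst's random coins. Each task below must succeed with probability at least $9/10$, for every $\rho$ and every analyst.

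- **Online shadow tomography.** For $t=1,\dots,m$, the mechanism receives $Q_t$ and must return $\operatorname{tr}(\rho Q_t)$ to within $\varepsilon$ before it sees $Q_{t+1}$.
- **Threshold comparison.** The mechanism receives up to $m$ pairs $(Q,c)$ with $c\in\mathbb R$. It replies *high*, asserting $\operatorname{tr}(\rho Q)\ge c-\varepsilon$, or *low*, asserting $\operatorname{tr}(\rho Q)\le c+\varepsilon$. The interaction ends after the $r$-th *high*, where $r\le m$. Every pair received must get a true reply.

For the analysis, each copy carries a purifying register that is never touched. Its initial state is a unit vector $\omega\in\mathbb C^d\otimes\mathbb C^d$. Put $\Pi=I-|\omega\rangle\langle\omega|$. The *damage* of a copy in state $\sigma$ is $\nu=\operatorname{tr}(\sigma\Pi)$.

### 2.2 Classical and Neyman–Pearson criteria on the population level

Call a damaged copy class 0 and a fresh copy class 1. A classifier is an observable $T$, with type I error $R_0(T)=\operatorname{tr}(\sigma T)$ and type II error $R_1(T)=1-\operatorname{tr}(\rho T)$. Following Li, Chen and Tong (2021), define
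$$\mathrm{CC}=\min_T\tfrac12\{R_0(T)+R_1(T)\},\qquad \mathrm{NPC}_\alpha=\min_{T:\,R_0(T)\le\alpha}R_1(T).$$

**Lemma 1.** *For every Hermitian $Y$ on $\mathbb C^d$,*
$$\operatorname{tr}(\rho Y)\,I-Y-Y^2\ \preceq\ (1+2\|Y\|)\,\Pi .$$

Taking $Y=T$ gives $\mathrm{NPC}_\alpha\ge1-2\alpha-3\nu$. Lemma 1 is the form of this bound for real-valued scores. It is an operator inequality, so it holds in every state, however the score was chosen.

As a toy example, let $\rho=|0\rangle\langle0|$, and let the damaged copy be $v=\sqrt{1-\nu}\,|0\rangle+\sqrt\nu\,|1\rangle$. Then
$$\mathrm{CC}=\tfrac12(1-\sqrt\nu),\qquad \mathrm{NPC}_0=1-\nu .$$
For $\nu=.01$, some observable is biased by $.1$. However, an observable that vanishes on the damaged copy has value at most $.01$ on $\rho$. Thus most of the bias lies where the damaged copy still has mass, and there it can be reweighted.

## 3 Sample-level procedure

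We construct a mechanism for threshold comparison. It divides the copies into batches $0,\dots,L$ of sizes $n_0,\dots,n_L$. Set
$$L=\max\{1,\lceil\log_2r\rceil\},\quad H=\min\{2^L,\log(2d)\},\quad M=(2L+1)(m+2^L),\quad \Lambda=\log(1000M/\varepsilon).$$
For $j\ge0$, set
$$r_j=2^{L-j},\qquad \theta_j=\frac{\varepsilon}{4(j+2)^2},\qquad t_j=\frac2{r_j\theta_j},\qquad x_j=r_{j+1}\theta_{j+1}^2,$$
$$a_j=\frac1{16}\min\Big\{x_j,\sqrt{x_j/H}\Big\},\qquad n_j=\Big\lceil 2000\,(j+2)\,\Lambda\,\theta_{j+1}^{-2}\big(1+(x_jH)^{1/4}\big)\Big\rceil .$$

### 3.1 Bias-corrected estimates

For an operator $O$ on one copy, let $O^{(j)}$ be its average over the copies in batch $j$. Each batch has a Hermitian $d\times d$ *scoring matrix* $Y_j$. It is stored classically and is initially zero.

If $\log(2d)\le2^L$, define a *barrier* and its derivative by
$$B_j(Y)=\frac{a_j}H\log\frac{\operatorname{tr}\cosh(2HY)}d,\qquad B_j'(Y;Q)=2a_j\,\frac{\operatorname{tr}(Q\sinh(2HY))}{\operatorname{tr}\cosh(2HY)} .$$
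Otherwise put $B_j=B_j'=0$. The estimate of $\operatorname{tr}(\rho Q)$ from batch $j$ is the operator
$$E_j=(Q+Y_jQ+QY_j)^{(j)}+B_j'(Y_j;Q)\,I .$$
For diagonal matrices, the first term is a sample mean with weights $1+2Y_j$. So $I+2Y_j$ plays the role of a density ratio.

### 3.2 The cascade of left-out batches

Let $p_b(x)=1/(1+e^{-x/b})$. A *test* of a Hermitian operator $D$ at width $b$ is the measurement with Kraus operators $\sqrt{p_b(D)}$ and $\sqrt{1-p_b(D)}$. On the first outcome we say that the test *fires*.

Given $(Q,c)$, the mechanism repeats the following *trial* until it replies or aborts.

1. **Link 0.** Test $D=E_0-cI$ at width $\theta_0/\Lambda$. The tentative reply is *high* if the test fires, and *low* otherwise.
2. **Links $j=1,\dots,L$.** For each $j$ and each sign $s=\pm1$ in turn, test $D=s(E_{j-1}-E_j)-2\theta_jI$ at width $\theta_j/\Lambda$. As soon as a test fires, update
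$$Y_{j-1}\leftarrow Y_{j-1}-s\,t_ja_{j-1}Q,\qquad Y_j\leftarrow Y_j+s\,t_ja_jQ,$$
and end the trial. Abort if link $j$ has now fired $r_j$ times, or if some score has norm greater than 1.
3. If no test in step 2 fires, give the tentative reply.

Each batch is left-out data for the batch before it. Later links have smaller budgets, so later batches suffer less damage.

### 3.3 Revisiting the toy example at the sample level

In the toy example, take $Q=I-|v\rangle\langle v|$. Its true value is $\nu$, but $\langle Q+YQ+QY\rangle_v=0$ for every $Y$. No reweighting repairs this error.

Lemma 1 limits this part of the bias to order $\nu$. The barrier supplies an additive correction of order $a_j$, which Proposition 1 shows to be larger than the expected damage. Only this correction involves the dimension.

## 4 Theoretical properties

In the analysis, we halt the run at the first false reply, if there is one. Let $\Psi_k$ be the normalized state of all copies and purifying registers, given the outcomes of the first $k$ tests. Let $\Psi_{\rm end}$ be the state when the run halts.

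### 4.1 A deviation result for the batches

The effect of a test on one copy is proportional to the probability that the test fires.

**Lemma 2.** *Let $D=A+D'$, where $A$ acts on one copy, $D'$ acts on the others, both are Hermitian, and $\|A\|\le b$. Put $f_1=\sqrt{p_b}$ and $f_0=\sqrt{1-p_b}$. For every Hermitian $O$ on that copy and its purifying register,*
$$\pm\Big(\sum_{o=0,1}f_o(D)\,O\,f_o(D)-O\Big)\ \preceq\ 8\,\|O\|\,\frac{\|A\|^2}{b^2}\,p_b(D).$$

**Proposition 1.** *Put $\nu_j=a_j/\{500(j+2)^2\}$. Let $O_1,O_2,\dots$ be Hermitian one-copy operators of norm at most 1, where $O_k$ is determined by the first $k-1$ outcomes. Then*
$$\Big|\,\mathbb E\sum_k\big(\langle O_k^{(j)}\rangle_{\Psi_k}-\langle O_k^{(j)}\rangle_{\Psi_{k-1}}\big)\Big|\le\nu_j .$$
*In particular, $\mathbb E\langle\Pi^{(j)}\rangle_{\Psi_{\rm end}}\le\nu_j$.*

### 4.2 Accuracy of the cascade

**Proposition 2.** *The run aborts with probability at most $.012$.*

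When two adjacent batches disagree, we do not know which one is wrong. The proof does not need to know. The two scores move in opposite directions, and the unknown value $\operatorname{tr}(\rho Q)$ cancels from their combined progress. Lemma 1 bounds the total progress that is possible.

**Proposition 3.** *The run ends in a false reply with probability at most $.012$.*

These two propositions give the central guarantee.

**Theorem 1.** *The cascade solves threshold comparison with*
$$n=O\left(\log\frac{2m}\varepsilon\left[\frac{\log^6(2r)}{\varepsilon^2}+\frac{(r\min\{r,\log d\})^{1/4}}{\varepsilon^{3/2}}\right]\right)\ \text{copies.}$$

### 4.3 Sample complexity of online shadow tomography

**Theorem 2.** *Online shadow tomography can be solved with*
$$n=O\left(\frac{\sqrt{\log d}+\log^6(1/\varepsilon)}{\varepsilon^2}\,\log\frac{2m\log(2d)}\varepsilon\right)\ \text{copies.}$$

The lower bound is classical. It follows the composition argument of Lyu and Talwar (2024) and the interactive fingerprinting attack of Steinke and Ullman (2015). We include a proof so that the range of parameters can be checked.

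**Proposition 4.** *Suppose that $\varepsilon\le10^{-3}$, $m\ge(\log(d)/\varepsilon)^{16}$ and $d\ge(\log(m)/\varepsilon)^{24}$. Then online shadow tomography requires $\Omega(\sqrt{\log d}\,\log m/\varepsilon^2)$ copies, even for diagonal states and observables.*

The two bounds together give the main conclusion.

**Theorem 3.** *Under the conditions of Proposition 4, if also $\log d\ge\log^{12}(1/\varepsilon)$, then the sample complexity of online shadow tomography is*
$$\Theta\left(\frac{\sqrt{\log d}\,\log m}{\varepsilon^2}\right).$$

**Remark 1.** Without the last condition, the two bounds differ by a factor $O(\log^6(1/\varepsilon))$. In the range of Theorem 3, non-commuting observables cost only a constant factor more than commuting ones.

## 5 Applications

### 5.1 Application 1: estimation in unbounded dimension

**Corollary 1.** *In every dimension, online shadow tomography can be solved with*
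$$O\left(\log\frac{2m}\varepsilon\left[\frac{\log^6(2m/\varepsilon)}{\varepsilon^2}+\frac{\sqrt{m\log(1/\varepsilon)}}{\varepsilon^{3/2}}\right]\right)\ \text{copies.}$$

Up to logarithms, this improves the leading term $\sqrt m/\varepsilon^2$ by a factor $\varepsilon^{-1/2}$. In particular, $1/\varepsilon$ adaptive observables cost only a polylogarithmic factor more than a single one.

### 5.2 Application 2: ranking adaptively designed observables

Suppose that $Q_t$ records the success of the $t$-th candidate classifier on a labelled quantum example. An analyst wants to know which candidate ranks first so far. This is a quantum version of the leaderboard problem of Blum and Hardt (2015).

**Corollary 2.** *In every dimension, $O(\varepsilon^{-2}\log^6(1/\varepsilon)\log(2m/\varepsilon))$ copies suffice for the following, with probability at least $9/10$. After each of $m$ adaptive submissions, the mechanism reports $\max_{u\le t}\operatorname{tr}(\rho Q_u)$ to within $\varepsilon$, and it names a submission whose value is within $\varepsilon$ of this maximum.*

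## 6 Conclusion and perspectives

Damaged copies remain useful long after their plain estimates have become inaccurate. Correcting their bias yields the optimal number of copies for online shadow tomography with many observables.

Three questions are not settled here. For $m\ll\log(d)/\varepsilon^2$, our dimension-free term $\sqrt m/\varepsilon^{3/2}$ exceeds the classical lower bound $\sqrt m/\varepsilon$, and we do not know which is correct. We have not tried to optimize the term $\log^6(1/\varepsilon)$. Finally, the procedure stores $d\times d$ matrices and measures whole batches jointly, so it is efficient in copies but not in the number of qubits.

## Appendix A. Proofs

We use one standard matrix inequality. For Hermitian $X$ and $Z$,
$$\log\operatorname{tr}e^{X+Z}\le\log\operatorname{tr}e^X+\frac{\operatorname{tr}(e^XZ)}{\operatorname{tr}e^X}+\frac{\|Z\|^2}2 .\tag{1}$$
It follows from the Golden–Thompson inequality $\operatorname{tr}e^{X+Z}\le\operatorname{tr}(e^Xe^Z)$ and Hoeffding's lemma, applied to the distribution of $Z$ in the state $e^X/\operatorname{tr}e^X$. We also use $\sum_{j\ge0}(j+2)^{-2}<.65$.

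### A.1 Proof of Lemma 1

Let $y=\operatorname{tr}(\rho Y)=\langle Y\rangle_\omega$. Take any vector $v$ and put $u=\Pi v$. Since $v-u$ is a multiple of $\omega$, we have $\langle v-u|(Y-y)|v-u\rangle=0$. Expanding this and using $\langle u|v\rangle=\|u\|^2$ gives
$$\langle v|(Y-y)|v\rangle=2\operatorname{Re}\langle u|Yv\rangle-\langle u|(Y+y)|u\rangle\ge-\|Yv\|^2-\|u\|^2-2\|Y\|\,\|u\|^2 .$$
This is the claim. ∎

### A.2 Proof of Lemma 2

Since $f_0^2+f_1^2=1$, the operator to be bounded equals
$$-\tfrac12\sum_o\big[f_o(D),[f_o(D),O]\big].$$
The operator $D'$ commutes with $A$ and $O$. So we may restrict to an eigenspace on which $D'=x$.

There, $f_o(D)$ may be replaced inside the commutators by $\delta_o=f_o(x+A)-f_o(x)I$. Direct differentiation gives $|f_o'|\le\sqrt{p_b}/(2b)$ and $0\le(\log p_b)'\le1/b$. Hence
$$e^{-1}p_b(x)\le p_b(x+u)\le e\,p_b(x)\quad\text{for }|u|\le b,$$
and therefore $\|\delta_o\|^2\le e\,p_b(x)\|A\|^2/(4b^2)$.

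Each double commutator has norm at most $4\|\delta_o\|^2\|O\|$. The whole operator thus has norm at most $e\,p_b(x)\|O\|\|A\|^2/b^2$ on this eigenspace. Finally, $p_b(x)I\preceq e\,p_b(D)$ there, and $e^2<8$. ∎

### A.3 Proof of Proposition 1

Links $1,\dots,L$ fire fewer than $r_0=2^L$ times in total. So there are at most $m+2^L$ trials and at most $M$ tests. A firing of link 0 is followed by a *high* reply or by a firing of another link. Hence link 0 fires at most $2r_0$ times.

Batch $j$ is measured only by links $j$ and $j+1$. Together they fire at most $3r_j$ times, and their widths are at least $\theta_{j+1}/\Lambda$. Before any test we have $\|Y_j\|\le1$. So each copy in batch $j$ enters the tested operator through a term of norm at most $3/n_j\le\theta_{j+1}/\Lambda$.

Apply Lemma 2 to each copy and average over the batch. Given the past, a test at link $j$ or $j+1$ changes the expectation of $\langle O_k^{(j)}\rangle$ by at most
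$$\frac{72\Lambda^2}{(n_j\theta_{j+1})^2}\;\mathbb P(\text{the test fires}\mid\text{past})$$
in absolute value. Other tests commute with $O_k^{(j)}$ and leave this expectation unchanged.

Summing over tests bounds the quantity in the proposition by
$$\frac{216\,r_j\Lambda^2}{(n_j\theta_{j+1})^2}=\frac{432\,x_j\Lambda^2}{n_j^2\theta_{j+1}^4}\le\frac{432\cdot16}{2000^2}\cdot\frac{a_j}{(j+2)^2}\le\nu_j .$$
Here we used $x_j=16a_j\max\{1,\sqrt{x_jH}\}$. For the last assertion, take $O_k=\Pi$ and note that $\langle\Pi^{(j)}\rangle_{\Psi_0}=0$. ∎

### A.4 Proof of Proposition 2

**Step 1: the barrier.** Suppose that $\log(2d)\le2^L$, so that $H=\log(2d)$. Clearly $B_j\ge0$ and $B_j(0)=0$. If $\|Y\|\ge1$, then $\operatorname{tr}\cosh(2HY)\ge e^{2H}/2=2d^2$, so $B_j(Y)\ge a_j$.

Applying (1) with $X=2H(Y\oplus-Y)$ and $Z=2Hh(Q\oplus-Q)$ gives, for every real $h$,
$$B_j(Y+hQ)\le B_j(Y)+hB_j'(Y;Q)+2a_jHh^2 .\tag{2}$$

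Suppose instead that $\log(2d)>2^L$. Then (2) is trivial, and $a_j\le\theta_{j+1}/16$. Throughout the run,
$$\|Y_j\|\le(r_jt_j+r_{j+1}t_{j+1})a_j\le4a_j/\theta_{j+1}<1 .$$

Let $F_j$ be the number of firings of link $j$, and define at the end of the run
$$\Gamma=\sum_{j=1}^L\frac{F_j}{r_j}+\sum_{j=0}^L\frac{B_j(Y_j)}{a_j}\ \ge0 .$$
In both cases, an abort implies $\Gamma\ge1$. It therefore suffices to show that $\mathbb E\Gamma\le.012$.

**Step 2: the potential.** Consider the operator
$$\Phi=\sum_{j=0}^L\frac1{a_j}\Big[\operatorname{tr}(\rho Y_j)\,I-(Y_j+Y_j^2)^{(j)}-B_j(Y_j)\,I\Big].$$
It is initially zero. We follow its value in the current state, separating the effect of each measurement from the effect of the update that may follow it.

Before each test, $\|Y_j+Y_j^2\|\le2$. By Proposition 1, the measurements lower the expected value of $\Phi$ by at most $2\sum_j\nu_j/a_j$ in total.

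**Step 3: the gain from an update.** Write $\mu=\operatorname{tr}(\rho Q)$. By (2) and $Q^2\preceq I$, replacing $Y_j$ by $Y_j+hQ$ increases the $j$-th bracket, in the operator order, by at least
$$h(\mu I-E_j)-h^2(1+2a_jH)I .$$

Suppose that link $j\ge1$ fires with sign $s$, and let $D$ be the tested operator. Adding the contributions of batches $j-1$ and $j$ cancels $\mu$. So $\Phi$ increases by at least
$$t_j\,s(E_{j-1}-E_j)-t_j^2\sum_{i=j-1}^{j}a_i(1+2a_iH)\,I\ \succeq\ t_j(D+2\theta_jI)-\frac1{r_j}I .$$
Here we used $a_i(1+2a_iH)\le x_i/8$ and $x_j\le x_{j-1}=r_j\theta_j^2$.

The firing operator $\sqrt{p_b(D)}$ commutes with $D$, where $b=\theta_j/\Lambda$. If the state before the test is $\Psi$, the expected gain is therefore at least
$$t_j\big\langle(D+2\theta_j)\,p_b(D)\big\rangle_\Psi-\frac1{r_j}\langle p_b(D)\rangle_\Psi .$$

For all real $x$, we have $(x+\theta_j)p_b(x)\ge-\theta_je^{-\Lambda}$. This is clear for $x\ge-\theta_j$. For $x=-\theta_j-bu$ with $u>0$, the left side is at least $-bue^{-u}e^{-\Lambda}$.

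Since $t_j\theta_j=2/r_j$, the expected gain is at least
$$\frac1{r_j}\,\mathbb P(\text{the test fires}\mid\text{past})-2e^{-\Lambda}.$$
Summing over at most $M$ tests and including Step 2, we obtain
$$\mathbb E\langle\Phi\rangle_{\Psi_{\rm end}}\ge\mathbb E\sum_{j=1}^L\frac{F_j}{r_j}-2Me^{-\Lambda}-2\sum_{j=0}^L\frac{\nu_j}{a_j}.\tag{3}$$

**Step 4: the Neyman–Pearson bound.** One update changes $Y_j$ by at most $t_{j+1}a_j\le\theta_{j+1}/8\le1$ in norm. So $\|Y_j\|\le2$ at the end of the run. Lemma 1, averaged over batch $j$, gives
$$\operatorname{tr}(\rho Y_j)I-(Y_j+Y_j^2)^{(j)}\preceq5\,\Pi^{(j)}.$$
By Proposition 1,
$$\mathbb E\langle\Phi\rangle_{\Psi_{\rm end}}\le5\sum_{j=0}^L\frac{\nu_j}{a_j}-\mathbb E\sum_{j=0}^L\frac{B_j(Y_j)}{a_j}.\tag{4}$$
Combining (3) and (4) yields
$$\mathbb E\Gamma\le7\sum_j\frac{\nu_j}{a_j}+2Me^{-\Lambda}\le\frac{7\times.65}{500}+.002\le.012 .\qquad∎$$

### A.5 Proof of Proposition 3

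Let $w$ be the probability of a false reply. Since $r_L=1$, we have $Y_L=0$ at the start of every trial. Hence $E_L=Q^{(L)}$.

Fix a trial and write $\mu=\operatorname{tr}(\rho Q)$. At most one of the two replies is false. Put $s=1$ if *high* is false, and $s=-1$ if *low* is false.

The operators $E_0,\dots,E_L$ act on different batches and stay fixed during the trial. So all tests in the trial commute. The Kraus operator of the false reply is $\sqrt{\pi(E_0,\dots,E_L)}$, where $\pi$ is the product of the probabilities of the required outcomes.

Consider joint eigenvalues $(e_0,\dots,e_L)$. If $s(e_0-c)\le-\theta_0$, or if $|e_{j-1}-e_j|\ge3\theta_j$ for some $j$, then one factor of $\pi$ is at most $e^{-\Lambda}$. Otherwise,
$$s(e_L-c)>-3\sum_{j\ge0}\theta_j>-\varepsilon/2 .$$
The reply is false, so $s(c-\mu)>\varepsilon$, and therefore $s(e_L-\mu)>\varepsilon/2$. Since $|e_L-\mu|\le1$, in all cases
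$$\pi\cdot s(e_L-\mu)\ge\tfrac\varepsilon2\,\pi-\tfrac32e^{-\Lambda}.$$

Take expectations in the state at the start of the trial, and sum over trials. This gives
$$\mathbb E\Big[\mathbf 1\{\text{false reply}\}\,\big\langle s(Q^{(L)}-\mu)\big\rangle_{\Psi_{\rm end}}\Big]\ge\frac{\varepsilon w}2-\frac32Me^{-\Lambda},\tag{5}$$
where $Q$, $\mu$ and $s$ refer to the last trial.

On the other hand, Lemma 1 with $Y=-s\varepsilon Q/4$ gives
$$s(Q-\mu I)\preceq\frac\varepsilon4I+\frac{12}\varepsilon\,\Pi .$$
By Proposition 1, the left side of (5) is at most $\varepsilon w/4+12\nu_L/\varepsilon$. Since $\nu_L\le x_L/8000\le\varepsilon^2/8000$, we conclude that
$$w\le\frac{48\nu_L}{\varepsilon^2}+\frac{6Me^{-\Lambda}}\varepsilon\le.012 .\qquad∎$$

### A.6 Proof of Theorem 1

By Propositions 2 and 3, the mechanism fails with probability at most $.024$. Since $x_j\le2^{L-j}\varepsilon^2$,
$$\sum_{j=0}^Ln_j=O\Big(\frac\Lambda{\varepsilon^2}\sum_{j=0}^L(j+3)^5\big\{1+2^{-j/4}(2^L\varepsilon^2H)^{1/4}\big\}\Big)=O\Big(\frac\Lambda{\varepsilon^2}\big\{L^6+(2^L\varepsilon^2H)^{1/4}\big\}\Big).$$
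It remains to note that $2^L\le2r$, that $H\le2\min\{r,\log d\}$, and that $\Lambda=O(\log(2m/\varepsilon))$. ∎

### A.7 Proof of Theorem 2

We use the online learner of Aaronson et al. (2018), with comparisons at tolerance $\tau=\varepsilon/3$. Maintain a Hermitian matrix $Z$, initially zero, and the state $\gamma=e^Z/\operatorname{tr}e^Z$.

Given $Q$, submit $(Q',\operatorname{tr}(\gamma Q')+2\tau)$ for $Q'=Q$ and then for $Q'=I-Q$. As soon as a reply is *high*, replace $Z$ by $Z+\tau Q'$ and start again with the same $Q$. If both replies are *low*, output $\operatorname{tr}(\gamma Q)$.

Suppose that all replies are true. Then every output has error at most $3\tau=\varepsilon$. A *high* reply gives $\operatorname{tr}(\rho Q')\ge\operatorname{tr}(\gamma Q')+\tau$. By (1), the resulting update raises
$$\operatorname{tr}(\rho Z)-\log(\operatorname{tr}e^Z/d)$$
by at least $\tau^2/2$. This quantity starts at zero and never exceeds $\log d$.

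So there are fewer than $r=\lfloor2\log(d)/\tau^2\rfloor+1$ updates, and at most $2(m+r)$ comparisons. Apply Theorem 1 with these values. We have
$$\frac{(r\log d)^{1/4}}{\varepsilon^{3/2}}=O\Big(\frac{\sqrt{\log d}}{\varepsilon^2}\Big),\qquad \log^6(2r)=O\big(\sqrt{\log d}+\log^6(1/\varepsilon)\big),$$
which gives the stated bound. ∎

### A.8 Proof of Proposition 4 and Theorem 3

Notation in this subsection is local. Copies of a diagonal state are independent classical samples, so we may give the samples themselves to the mechanism. Put
$$T=\lfloor\tfrac12\log_2d\rfloor,\quad K=\lfloor\tfrac12\log_2m\rfloor,\quad h=\lfloor1/(480000\,\varepsilon^2)\rfloor,\quad G=Kh,\quad N=10^6G^2T .$$
The hypotheses imply $GN2^T\le d$ and $T2^K(2h)^4\le m$.

**Sign vectors.** Take a four-wise independent family of at most $(2h)^4$ vectors in $\{\pm1\}^h$. One is obtained from polynomials of degree at most three over a field of characteristic two. For a uniform member $s$ of this family, the second and fourth moments give
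$$\mathbb E|\langle s,w\rangle|\ge\|w\|_2/\sqrt3\ge\|w\|_1/\sqrt{3h}.$$
Let $\mathcal S\subset\{\pm1\}^G$ consist of all concatenations $(\pm s,\dots,\pm s)$ of $K$ blocks. Choosing the best sign in each block gives
$$\max_{s\in\mathcal S}\langle s,w\rangle\ge\|w\|_1/\sqrt{3h}\qquad(w\in\mathbb R^G).\tag{6}$$

**The population.** There are $G$ groups of $N$ individuals. Individual $(g,i)$ has an independent uniform key $\kappa_{g,i}\in\{0,1\}^T$. The distribution is uniform on the points $(g,i,\kappa_{g,i})$ of $[G]\times[N]\times\{0,1\}^T$.

The analyst gives each individual a number $u_{g,i}$, initially $1/2$. An individual is *active* while $u_{g,i}\in[1/4,3/4]$. Put $\eta=1/(8\sqrt T)$.

**Round $t=1,\dots,T$.** Let $\mu_g$ be the active fraction of group $g$. The analyst draws independent uniform $p_g\in[0,1]$. It draws independent $z_{g,i}\sim\mathrm{Bernoulli}(p_g)$ for active individuals, and sets $z_{g,i}=0$ for the others. For each $s\in\mathcal S$, it submits
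$$(g,i,b)\longmapsto\tfrac12\big\{1+s_g\,(z_{g,i}\oplus\kappa_{g,i,t}\oplus b_t)\big\}.$$
The true value is $\frac12+\langle s,\bar z\rangle/(2G)$, where $\bar z$ is the vector of group means. For an unsampled individual, $z_{g,i}\oplus\kappa_{g,i,t}$ is a fresh uniform bit. So the answers depend on $p_g$ only through the bits of the sampled active members of group $g$.

The analyst chooses $v\in[0,1]^G$ to minimize the largest difference between the answers and $\frac12+\langle s,v\rangle/(2G)$. It puts $x_g=\min\{1,v_g/\mu_g\}$, with $x_g=0$ if $\mu_g=0$. For each active individual it then sets
$$u_{g,i}\leftarrow u_{g,i}-\eta\,(x_g-p_g)(z_{g,i}-p_g).$$
All $u_{g,i}$ remain in $[0,1]$.

**Most individuals stay active.** In one round, $V_g=N^{-1}\sum_i(u_{g,i}-\frac12)^2$ grows by at most
$$\eta^2+2\eta\Big|N^{-1}\sum_{i\text{ active}}(u_{g,i}-\tfrac12)(z_{g,i}-p_g)\Big| .$$
The absolute value has expectation at most $1/(8\sqrt N)$, and $T\eta^2=1/64$. By Markov's inequality and a union bound over groups, with probability at least $.998$ we have $V_g\le1/32$ for all groups and rounds. On this event, $\mu_g\ge1-16V_g\ge1/2$.

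**The biases are recovered.** If the answers are accurate, then (6) gives $\|v-\bar z\|_1/G\le4\varepsilon\sqrt{3h}\le.01$. Also $\mathbb E|\bar z_g-\mu_gp_g|\le1/(2\sqrt N)$. Allowing for the failure probability $.1$, in every round
$$\frac1G\sum_g\mathbb E|x_g-p_g|\le.1+.002+.02+.001\le\frac18 .$$

**Fingerprinting.** This step is the fingerprinting lemma (cf. Dwork, Smith et al., 2015). Let $W_g=\sum(z_{g,i}-p_g)$, summed over the distinct sampled active members of group $g$. Condition on the sample and on earlier rounds, and put $\phi(p)=\mathbb E[x_g\mid p_g=p]$.

Then $\mathbb E[x_gW_g\mid p_g=p]=p(1-p)\phi'(p)$ and $\mathbb E[W_g\mid p_g]=0$. Integration by parts gives
$$\mathbb E[(x_g-p_g)W_g]=\int_0^1(2p-1)\phi(p)\,dp\ge\frac16-\mathbb E|x_g-p_g| .$$

So in each round, the sum of $u_{g,i}$ over the distinct sampled individuals falls by at least $\eta G/24$ in expectation. This sum starts at no more than $n/2$ and stays nonnegative. Therefore
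$$n\ge T\eta G/12=G\sqrt T/96=\Omega\big(\sqrt{\log d}\,\log m/\varepsilon^2\big),$$
which proves Proposition 4.

Under the conditions of Theorem 3, we have $\log^6(1/\varepsilon)\le\sqrt{\log d}$ and $\log(2m\log(2d)/\varepsilon)=O(\log m)$. So Theorem 2 matches this bound. ∎

### A.9 Proof of Corollaries 1 and 2

For Corollary 1, answer each observable by bisection of $[0,1]$, using $\lceil\log_2(2/\varepsilon)\rceil$ comparisons at tolerance $\varepsilon/2$. If the replies are true, the true value stays within $\varepsilon/2$ of the current interval. The final interval has length at most $\varepsilon/2$, so its midpoint is accurate. Apply Theorem 1 with both $r$ and the number of comparisons equal to $m\lceil\log_2(2/\varepsilon)\rceil$.

For Corollary 2, use tolerance $\tau=\varepsilon/3$. Maintain a record $R$, initially 0, and a leader, initially the first submission. Given $Q_t$, submit $(Q_t,R+2\tau)$. On *high*, raise $R$ by $\tau$, make $t$ the leader, and repeat. On *low*, report $R$ and the leader.

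If the replies are true, then at each report the leader has value at least $R$, and every submission so far has value at most $R+3\tau$. Since $R\le1$, there are at most $1/\tau$ *high* replies. Apply Theorem 1 with $r=\lfloor1/\tau\rfloor+1$ and $m+r$ comparisons. Then $\sqrt r/\varepsilon^{3/2}=O(\varepsilon^{-2})$, which gives the stated bound. ∎
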